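\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\FT}{\widehat}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{A Criterion for Spectral Cantor Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for the self-similar measure with
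integer base $N$ and integer digit set $\D$ to have an orthonormal basis of
exponentials. The condition holds or fails on a single finite approximation of the
measure, so spectrality is decidable. If $\gcd(2|\D|,N)$ has at most two prime
factors, in particular if $|\D|$ is a prime power, we prove that it is equivalent to
a tiling condition. These results extend the theorem of {\L}aba and Wang on
compatible pairs.
\end{abstract}

\maketitle

\section{Introduction}

Jorgensen and Pedersen \cite{JP} discovered that a singular measure may have an
orthonormal basis of exponentials. Write $e(t)=e^{2\pi it}$. A probability measure
$\mu$ on $\R$ is {\em spectral}, with {\em spectrum} $\Lambda$, if the functions
$e(\lambda x)$, $\lambda\in\Lambda$, form an orthonormal basis of $L^2(\mu)$. A finite
set is called spectral if the uniform measure on it is spectral.

Let $N$ be an integer with $|N|>1$, and let $\D\subset\Z$ have $q\geq2$ elements. We
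denote by $\mu_{N,\D}$ the law of $\sum_{j\ge1}d_jN^{-j}$, where the $d_j$ are
independent and uniform in $\D$. The sets $\frac1N\D$ and $\mathcal S$ form a {\em
compatible pair} if $q^{-1/2}[e(ds/N)]_{d\in\D,s\in\mathcal S}$ is a unitary matrix.
Improving on Strichartz \cite{Str}, {\L}aba and Wang \cite{LW} proved:

\begin{theo}[{\L}aba, Wang]\label{t:LW}
If $(\frac1N\D,\mathcal S)$ is a compatible pair for some $\mathcal S\subset\Z$, then
$\mu_{N,\D}$ is spectral.
\end{theo}

Dutkay, Haussermann and Lai \cite{DHL} extended this to all dimensions. The
hypothesis is not necessary, and An and Lai \cite{AL} found a wider sufficient
condition of product form. In the other direction, following Deng and Chen \cite{DC}
and Lu \cite{Lu}, Li \cite{Li} has shown that every spectral self-similar measure on
$\R$ with a single contraction ratio is an affine image of some $\mu_{N,\D}$.

It remains to decide which pairs $(N,\D)$ occur. This has been studied for $q\le5$
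\cite{Dai,Cao,AHL,Five} and for digit sets of special shape. For general $\D$, Chen,
Liu and Zheng \cite{CLZ} proved that spectrality forces $\D$ to tile $\Z$ weakly, and
left open whether $\D$ must tile. Our purpose is to give a condition that is both
necessary and sufficient for every $N$ and $\D$.

Translating or dilating $\D$ does not affect spectrality. Neither does the sign of
$N$, since the spectra of a measure depend only on the modulus of its Fourier
transform \cite{JP}. So we assume throughout that
$$
  N\ge2,\qquad \min\D=0,\qquad \gcd(\D)=1 .
$$
Put $m(\xi)=q^{-1}\sum_{d\in\D}e(-d\xi)$, and fix a positive integer $M$ such that
every {\em rational} zero of $m$ lies in $M^{-1}\Z$. Irrational zeros are allowed. For
a word $w=(d_1,\dots,d_k)\in\D^k$ let $x(w)=\sum_jd_jN^{k-j}$. The values of $x$ form
the set
$$
  \D_k=\D+N\D+\cdots+N^{k-1}\D .
$$
Give $\D^k$ the uniform probability measure, and for $t\in\Z$ define
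$\varphi_k(t)\in L^2(\D^k)$ by
$$
  \varphi_k(t)(w)=e\Bigl(\frac{t\,x(w)}{MN^k}\Bigr).
$$
We call $E\subset\Z$ a {\em block spectrum of order $k$} if the vectors
$\varphi_k(t)$, $t\in E$, span $L^2(\D^k)$, and two of them are orthogonal whenever
$t\not\equiv t'\pmod{N^k}$. This depends only on $E$ modulo $MN^k$. The Gram matrix is
thus block diagonal, with blocks of size at most $M$, whereas a compatible pair gives a
diagonal one.

\begin{theo}\label{t:main}
The following are equivalent:
\begin{itemize}
\item[\rm(a)] $\mu_{N,\D}$ is spectral.
\item[\rm(b)] There are block spectra of all orders.
\item[\rm(c)] There is a block spectrum of order $M+2^M$.
\end{itemize}
Moreover, every spectrum of $\mu_{N,\D}$ that contains $0$ lies in $M^{-1}\Z$.
\end{theo}

Condition (c) can be checked by a finite computation, see \S3. Together with \cite{Li},
this characterizes the spectral self-similar measures on $\R$ with a single ratio. The
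next theorem contains Theorem \ref{t:LW}, since a compatible pair makes every $\D_k$
spectral \cite[Lemma 2.2]{LW}. A related criterion, with an extra hypothesis on Fourier
zeros, is \cite[Theorem 6.2]{Four}.

\begin{theo}\label{t:suff}
If for some $k\ge M+2^M$ the set $\D_k$ has $q^k$ elements and is spectral, then
$\mu_{N,\D}$ is spectral.
\end{theo}

We turn to tilings. For a finite set $A$ of nonnegative integers let
$A(z)=\sum_{a\in A}z^a$, and let $S_A$ be the set of prime powers $s$ for which the
cyclotomic polynomial $\Phi_s$ divides $A(z)$. The Coven--Meyerowitz conditions are:
\begin{itemize}
\item[(T1)] $|A|=\prod_{s\in S_A}\Phi_s(1)$.
\item[(T2)] $\Phi_{s_1\cdots s_r}$ divides $A(z)$ whenever $s_1,\dots,s_r\in S_A$ are
powers of distinct primes.
\end{itemize}
Together they imply that $A$ tiles $\Z$ \cite{CM} and is spectral \cite{Lab}. Every tile
satisfies (T1), and it satisfies (T2) if $|A|$ has at most two prime factors \cite{CM}.
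The preprint \cite{Pra} removes the last restriction. With it, Theorem \ref{t:suff}
shows that $\mu_{N,\D}$ is spectral whenever the $\D_k$ are tiles with $q^k$ elements.
We prove the converse in a large range.

\begin{theo}\label{t:tile}
Suppose that $\gcd(2q,N)$ has at most two distinct prime factors. Then $\mu_{N,\D}$ is
spectral if and only if, for every $k$, the set $\D_k$ has $q^k$ elements and tiles $\Z$.
\end{theo}

The hypothesis holds for all $N$ if $q=2^ap^b$ with $p$ prime, and for all $\D$ if $N$ has
at most two prime factors. It also holds if $N$ is odd and $q$ has two prime factors. For
prime powers the answer is explicit. Let $v_p$ denote the $p$-adic valuation.

\begin{coro}\label{c:pp}
Let $q=p^r$ with $p$ prime. Then $\mu_{N,\D}$ is spectral if and only if $p\mid N$ and
$\Phi_{p^s}$ divides $\D(z)$ for $r$ values of $s\ge1$ that are distinct modulo $v_p(N)$.
For $q=p$ this says that $p\mid N$ and $\D$ is a complete residue system modulo $p$.
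\end{coro}

The method also gives a case of Fuglede's conjecture. The recent results \cite{SW,TZ}
restrict the order of an ambient cyclic group, while here only the cardinality is restricted.

\begin{theo}\label{t:fug}
A spectral set $A\subset\Z$ with $2^ap^b$ elements, where $p$ is prime and $a,b\ge0$,
tiles $\Z$.
\end{theo}

Theorems \ref{t:tile} and \ref{t:fug} use a theorem from the preprint of Fan and Kiss
\cite{FK}, stated in Lemma \ref{l:tile}. The proofs of Theorems \ref{t:main} and
\ref{t:suff} and of Corollary \ref{c:pp} rely on no preprint. We have not been able to
remove the hypothesis of Theorem \ref{t:tile}; doing so would prove that all spectral
subsets of finite cyclic groups tile. The proofs occupy \S2, and \S3 contains examples and
questions.

\section{Proofs of Theorems}

Write $\mu=\mu_{N,\D}$. Let $\HH=L^2(\D^{\mathbb N})$ with the uniform product measure, and
let $\pi(\omega)=\sum_j\omega_jN^{-j}$. We identify $L^2(\mu)$ with the functions of $\pi$
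in $\HH$, and $L^2(\D^k)$ with the functions of the first $k$ digits. Put
$e_\lambda=e(\lambda\pi)$. Under the splitting $\HH=L^2(\D^k)\otimes\HH$ we have
$e_{t/M}=\varphi_k(t)\otimes e_{t/(MN^k)}$. Set $m_k(\xi)=\prod_{j=1}^km(\xi/N^j)$. Then
$\FT\mu=\lim m_k$, this product vanishes only where a factor does, and
$\ip{\varphi_k(t)}{\varphi_k(t')}=m_k((t'-t)/M)$. The choice of $M$ gives
\begin{equation}\label{e:range}
  t\in\Z,\quad m\bigl(t/(MN^j)\bigr)=0\quad\Longrightarrow\quad N^j\mid t .
\end{equation}

The first lemma extends the rationality theorem of Fu and Song \cite{FS}, which is the case
of an orthogonal basis. The use of Galois conjugation for this purpose is theirs.

\begin{lem}\label{l:rat}
Let $A\subset\Z$ be finite and $0\in\Lambda\subset\R$. Suppose that the vectors
$(e(\lambda x))_{x\in A}$, $\lambda\in\Lambda$, span $\C^A$, and that two of them are
orthogonal whenever $\lambda-\lambda'\notin\Q$. Then $\Lambda\subset\Q$.
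\end{lem}

\begin{proof}
Let $\lambda_0=0,\lambda_1,\dots,\lambda_r\in\Lambda$ represent the cosets of $\Q$ that meet
$\Lambda$, and suppose $r\ge1$. Put $z_i=e(\lambda_i)$. For $i\geq1$ we have
$\sum_{x\in A}z_i^x=0$, so $z_i$ is an algebraic integer, and it is not a root of unity. Let
$P_i$ be the orthogonal projection onto the span of the vectors
$(e((\lambda-\lambda_i)x))_{x\in A}$, $\lambda\in\Lambda\cap(\lambda_i+\Q)$. Its entries are
cyclotomic numbers and its diagonal is positive. The hypothesis says that
$$
  \sum_iz_i^{x-y}P_i(x,y)=\delta_{xy}\qquad(x,y\in A).
$$
By Kronecker's theorem there is an automorphism $\sigma$ of $\overline\Q$ with
$|\sigma z_1|\ne1=|\sigma z_0|$. On cyclotomic numbers $\sigma$ commutes with complex
conjugation, so $\sigma P_i$ is again an orthogonal projection with positive diagonal.

Write $\sigma z_i=c\rho_iu_i$, where $c,\rho_i>0$, $\max\rho_i=1$ and $|u_i|=1$. The matrices
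$R_i(x,y)=u_i^{x-y}\sigma P_i(x,y)$ are orthogonal projections, and
$\sum_i\rho_i^{x-y}R_i(x,y)=\delta_{xy}$. Using this for $x\ge y$, and Hermitian symmetry for
$x<y$, we get
$$
  \sum_i\rho_i^{|x-y|}R_i(x,y)=\delta_{xy}.
$$
Every matrix in this sum is positive semidefinite. A term with $\rho_i=1$ is a nonzero
projection. A term with $\rho_i<1$ is positive definite, being the Schur product of the positive
definite matrix $[\rho_i^{|x-y|}]$ and a positive semidefinite matrix with positive diagonal.
Both kinds occur, so the sum has norm greater than $1$, a contradiction.
\end{proof}

\begin{lem}\label{l:nec}
If $\Lambda\ni0$ is a spectrum of $\mu$, then $\Lambda\subset M^{-1}\Z$, and $M\Lambda$ is a
block spectrum of every order.
\end{lem}

\begin{proof}
We first show that $L^2(\mu)=\HH$, which is also a consequence of \cite{DC}. Let $h$ be the
indicator of $\{\pi<1\}$. For $w\in\D^k$, the modulus of $\ip{1_w\otimes h}{e_\lambda}$ does not
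depend on $w$. Hence neither does the norm of the projection of $1_w\otimes h$ onto $L^2(\mu)$.
For the zero word, $1_w\otimes h$ is the indicator of $\{\pi<N^{-k}\}$ and lies in $L^2(\mu)$.
Therefore $1_w\otimes h\in L^2(\mu)$ for all $w$. Almost every $\omega$ has infinitely many shifts
in $\{\pi<1\}$, so every cylinder is, up to a null set, a countable union of the supports of these
functions. This proves $L^2(\mu)=\HH$.

Consequently the functions $e(\lambda x(w)/N^k)$, $\lambda\in\Lambda$, span $L^2(\D^k)$: if $v$ is
orthogonal to all of them, then $v\otimes1\perp e_\lambda$ for all $\lambda$. In particular $x$ is
injective on $\D^k$.

Next we work in the $\Q$-vector space $\R/\Q$; a similar partition into cosets is used in \cite{Lu}.
Let $\Theta$ be the image there of the irrational zeros of $m$. It is a finite set. An irrational
difference of elements of $\Lambda$ has image $N^j\theta$ with $\theta\in\Theta$, where $j$ is the index of a
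vanishing factor of $\FT\mu$. A given image allows only finitely many $j$.

Suppose $\lambda_1\in\Lambda\setminus\Q$. Every $\lambda\in\Lambda$ outside $\Q$ and $\lambda_1+\Q$ has
image $N^a\theta$, where $N^a\theta-N^b\theta'=\lambda_1$ for some $b\ge1$ and $\theta'\in\Theta$. If
$\theta,\theta'$ are independent, this equation has at most one solution $(a,b)$. Otherwise it becomes
$uN^a-vN^b=w$ with fixed nonzero integers $u,v,w$. Then $\min(a,b)$ is bounded and there are finitely many
solutions. So $\Lambda$ meets only finitely many cosets of $\Q$.

It follows that there is a $k$ with $m_k(\lambda-\lambda')=0$ for all irrational differences
$\lambda-\lambda'$. Lemma \ref{l:rat}, applied to $\D_k$ and $N^{-k}\Lambda$, gives $\Lambda\subset\Q$. Each
nonzero $\lambda\in\Lambda$ is now $N^j$ times a rational zero of $m$, so $\Lambda\subset M^{-1}\Z$. Finally,
if $t,t'\in M\Lambda$ are incongruent modulo $N^k$, then by \eqref{e:range} the vanishing factor of
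$\FT\mu((t'-t)/M)$ has index less than $k$. Thus $\varphi_k(t)\perp\varphi_k(t')$.
\end{proof}

Given $E\subset\Z$ and a residue class $r$ modulo $N^k$, let $H_r\subset L^2(\D^k)$ be the span of the
$\varphi_k(t)$ with $t\in E\cap r$. Representing the class by $0\le r<N^k$, we call
$$
  X_r=\{s\bmod M:\ r+N^ks\in E\}
$$
its {\em pattern}. Put $b_k=x(\omega_1,\dots,\omega_k)\bmod M$. Then
\begin{equation}\label{e:pat}
  \varphi_k(r+N^ks)=\varphi_k(r)\,e(sb_k/M).
\end{equation}

\begin{lem}\label{l:block}
\begin{itemize}
\item[\rm(a)] A block spectrum of order $k+1$ is also one of order $k$. For each class $r$ modulo $N^k$, the
space $H_r\otimes L^2(\D)$ is the orthogonal sum of the $H_{r'}$ over the classes $r'\subset r$ modulo $N^{k+1}$.
\item[\rm(b)] For $k\ge M$ the range of $b_k$ is a fixed set $B\subset\Z/M\Z$, and $(b_k)$ is an irreducible
aperiodic Markov chain on $B$.
\item[\rm(c)] There is a $c_0>0$ such that, for all $E$, $k\ge M$, classes $r$ modulo $N^k$ meeting $E$, and
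$v\in H_r$, we have $\max_{t\in E\cap r}|\ip{v}{\varphi_k(t)}|\ge c_0\|v\|$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We have $\varphi_{k+1}(t)=\varphi_k(t)\otimes u$ for some $u\in L^2(\D)$, so spanning is inherited.
Orthogonality is inherited by \eqref{e:range}. The orthogonal sum in question is contained in
$H_r\otimes L^2(\D)$. Summing dimensions over $r$ gives $q^{k+1}$ on both sides, so all the inclusions are
equalities.

(b) We have $b_{k+1}=Nb_k+\omega_{k+1}$ and $b_0=0$. The ranges increase because $0\in\D$, and they are
constant as soon as two consecutive ones agree. Given $b\in B$, choose $L\ge M$ with
$N^{2L}\equiv N^L\pmod M$, and $w\in\D^L$ with $x(w)\equiv b$. Then $M$ copies of $w$ followed by $L$ zeros
form a word of value $MN^Lb\equiv0$. So $b$ leads back to $0$, and $0$ has a loop.

(c) By (b), the laws of $b_k$, $k\ge M$, lie in a compact set of strictly positive distributions on $B$. For
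each such distribution and each of the finitely many patterns, \eqref{e:pat} shows that the two sides are norms
on one finite-dimensional space. The claim follows by compactness.
\end{proof}

Completeness will be obtained, as in \cite{Str,DHL}, by choosing frequencies at which $\FT\mu$ is not small.
The obstacle is the periodic zero set of \cite{DHL},
$$
  \ZZ=\{y\in\R:\ \FT\mu(y+n)=0\text{ for all }n\in\Z\}.
$$
In our setting it need not be empty, but it is detected at a bounded depth.

\begin{lem}\label{l:zero}
If $|\D_k|=q^k$ for all $k$, then there is an $L$ such that $m_L$ vanishes on $\ZZ$.
\end{lem}

\begin{proof}
Assume $\ZZ\neq\emptyset$. Since $\FT\mu$ is analytic and $\FT\mu(0)=1$, the set $\ZZ$ consists of a finite
number $J$ of classes modulo $1$ and contains no integer. As $\gcd(\D)=1$, we have $\theta=\max_{\ZZ}|m|<1$. If
$y\in\ZZ$ and $m(y/N)\ne0$, then $y/N\in\ZZ$, because $\FT\mu(y+Nn)=m(y/N)\FT\mu(y/N+n)$.

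Fix $y\in\ZZ$. If $m_k(y+n)\ne0$, then $(y+n)/N^j\in\ZZ$ for $1\le j\le k$. Hence $|m_k(y+n)|\le\theta^k$, and
$m_k(y+n)$ is nonzero for at most $J$ residues $n$ modulo $N^k$. For $0\le c<N^k$ we have
$$
  \sum_{n\bmod N^k}m_k(y+n)\,e\Bigl(\frac{nc}{N^k}\Bigr)
  =\frac{N^k}{q^k}\,e\Bigl(\frac{-yc}{N^k}\Bigr)\sum_{j:\ c+jN^k\in\D_k}e(-yj).
$$
The inclusions $\D_k\subset[0,N^k\max\D)$ give $q\le N$, so the last sum has modulus at most $J\theta^k$. They
also give $0\le j<\max\D$, so that this sum takes its values in a finite set independent of $k$ and $c$. For
large $k$ it therefore vanishes for all $c$. By Fourier inversion, $m_k(y+n)=0$ for all $n$. Only $J$ values of
$y$ need to be considered.
\end{proof}

Let $\FT\Z=\varprojlim\Z/MN^k\Z$. This ring contains $\Z$, and $\varphi_k(\gamma)$ makes sense for
$\gamma\in\FT\Z$. We call $\Gamma\subset\FT\Z$ a {\em tree} if its reduction modulo $MN^k$ is a block spectrum of
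order $k$ for every $k$. Distinct integers $t$ in a tree give orthogonal exponentials $e_{t/M}$.

\begin{lem}\label{l:tree}
Suppose that a tree exists. Then there is an $\varepsilon>0$ such that the following hold for every tree $\Gamma$.
\begin{itemize}
\item[\rm(a)] If $r$ is a class modulo $N^k$ and $g\in MN^k\FT\Z$, then replacing $\Gamma\cap r$ by
$(\Gamma\cap r)+g$ gives a tree.
\item[\rm(b)] Let $t\in\Gamma\cap\Z$, and let $r_k$ be its class modulo $N^k$. The spaces $H_{r_k}\otimes\HH$
decrease to $\C e_{t/M}$.
\item[\rm(c)] If $k\ge M$, $r$ is a class modulo $N^k$ and $0\ne v\in H_r$, then there is an integer $t$,
congruent modulo $MN^k$ to an element of $\Gamma\cap r$, with $|\ip{v\otimes1}{e_{t/M}}|\ge\varepsilon\|v\|$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Nothing changes at orders $j\le k$. For $j>k$, the vectors $\varphi_j(\gamma)$ with $\gamma\in\Gamma\cap r$ are
multiplied by $\varphi_j(g)$, a unimodular function of the digits $k+1,\dots,j$. This preserves their inner
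products. It also preserves their span, which is $H_r\otimes L^2(\D^{j-k})$ by Lemma \ref{l:block}(a).

(b) The spaces decrease by Lemma \ref{l:block}(a), and they contain $e_{t/M}$. Let $g$ lie in all of them. Its
conditional expectation on the first $k$ digits belongs to $H_{r_k}$, so by \eqref{e:pat} it has the form
$\varphi_k(t)h_k(b_k)$. Hence $h_k(b_k)\to g\,\overline{e_{t/M}}$ in $\HH$. By Lemma \ref{l:block}(b), the $h_k$ with
$k\geq M$ are uniformly bounded on $B$, and the covariance of $h_k(b_k)$ with any fixed function of finitely many
digits tends to $0$. So the limit is constant.

(c) The existence of a tree implies $|\D_k|=q^k$ for all $k$. Take $L$ from Lemma \ref{l:zero}, and put
$c_1=c_0N^{-L/2}$. The vector $v\otimes1\in L^2(\D^{k+L})$ lies in an orthogonal sum of at most $N^L$ blocks of order
$k+L$. Apply Lemma \ref{l:block}(c) to its largest component. This gives an integer $t_0$, congruent modulo
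$MN^{k+L}$ to an element of $\Gamma\cap r$, such that
$$
  |\ip{v}{\varphi_k(t_0)}|\,|m_L(y)|=|\ip{v\otimes1}{\varphi_{k+L}(t_0)}|\ge c_1\|v\|,
  \qquad y=\frac{t_0}{MN^k}.
$$
Thus $|\ip{v}{\varphi_k(t_0)}|\ge c_1\|v\|$ and $|m_L(y)|\ge c_1$. The set $\{|m_L|\ge c_1\}$ is closed, periodic and
disjoint from $\ZZ$. On it the lower semicontinuous periodic function $\sup_n|\FT\mu(\cdot+n)|$ exceeds a constant
$c_2>0$. Choose $n$ with $|\FT\mu(y+n)|\ge c_2$ and put $t=t_0+nMN^k$. Then
$\ip{v\otimes1}{e_{t/M}}=\ip{v}{\varphi_k(t_0)}\FT\mu(y+n)$, so $\varepsilon=c_1c_2$ works.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:main}]
Lemma \ref{l:nec} gives (a)$\Rightarrow$(b) and the last assertion, and (b)$\Rightarrow$(c) is trivial.

(c)$\Rightarrow$(b). For $X\subset\Z/M\Z$ let $\rho(X)$ be the rank of $[e(sb/M)]_{s\in X,b\in B}$. By \eqref{e:pat},
$\dim H_r=\rho(X_r)$ at all orders $k\ge M$. The {\em parts} of a set $Y\subset\Z/MN\Z$ are the sets
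$Y_c=\{s\bmod M: c+Ns\in Y\}$, $0\le c<N$. Call $Y$ a {\em refinement} of $X$ if it reduces to $X$ modulo $M$ and
\begin{itemize}
\item[(R1)] whenever $s,s'\in Y$ are incongruent modulo $N$, we have $m(N^i(s-s')/M)=0$ for some $i\ge0$;
\item[(R2)] $\sum_c\rho(Y_c)=q\rho(X)$.
\end{itemize}
In (R1) one may take $i<M$, since the residues $N^i(s-s')\bmod M$ take all their values for such $i$.

Let $E$ be a block spectrum of order $k\ge M$, and let $E'$ have the same residues modulo $MN^k$. We claim that $E'$ is a
block spectrum of order $k+1$ if and only if each set $\{s\bmod MN:r+N^ks\in E'\}$ is a refinement of $X_r$. Indeed,
orthogonality between different classes modulo $N^k$ is inherited from $E$. Within one class, the inner product of
$\varphi_{k+1}(r+N^ks')$ and $\varphi_{k+1}(r+N^ks)$ is $\prod_{i=-1}^{k-1}m(N^i(s-s')/M)$. The factor with $i=-1$ is
nonzero if $N\nmid s-s'$, by \eqref{e:range}. So the required orthogonality is (R1). Given (R1), spanning is equivalent to
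(R2), as in Lemma \ref{l:block}(a). The patterns of $E'$ at order $k+1$ are the parts of these refinements.

Let $\X_0$ be the family of nonempty subsets of $\Z/M\Z$. Let $\X_{i+1}$ consist of the members of $\X_0$ that have a
refinement whose nonempty parts all lie in $\X_i$. These families decrease, so $\X_{2^M}=\X_{2^M+1}$. If $E$ has order
$M+2^M$, its nonempty patterns at order $M$ lie in $\X_{2^M}$. They can therefore be refined indefinitely, which gives (b).

(b)$\Rightarrow$(a). By Lemma \ref{l:block}(a) and K\"onig's lemma a tree exists. For a finite set $T$ of integers in a tree
$\Gamma$, and $f\in\HH$, put
$$
  d(f,T)=\|f\|^2-\sum_{t\in T}|\ip{f}{e_{t/M}}|^2 .
$$
We claim that if $f$ depends on finitely many digits, then there are a tree $\Gamma'$ and a finite set $T'$ with
$T\subset T'\subset\Gamma'\cap\Z$ and
\begin{equation}\label{e:gain}
  d(f,T')\le(1-\varepsilon^2/2)\,d(f,T).
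\end{equation}
Assume $d(f,T)>0$. Take $k\ge M$ so large that $f\in L^2(\D^k)$ and the elements of $T$ are distinct modulo $N^k$. Write
$f=\sum_rv_r$ with $v_r\in H_r$. By Lemma \ref{l:tree}(b), the sum of $\|v_r\|^2$ over the classes that miss $T$ tends to
$d(f,T)$ as $k\to\infty$. Fix $k$ for which it is at least $d(f,T)/2$.

For each such class with $v_r\ne0$, choose $t_r$ by Lemma \ref{l:tree}(c), and translate $\Gamma\cap r$ as in Lemma
\ref{l:tree}(a) so that it contains $t_r$. The classes meeting $T$ are left alone. Since $\varphi_k(t_r)\in H_r$, we have
$\ip{f}{e_{t_r/M}}=\ip{v_r\otimes1}{e_{t_r/M}}$. Adding the $t_r$ to $T$ gives \eqref{e:gain}.

Now start from $T=\emptyset$, and apply the claim along a sequence that lists each member of a countable dense set of such
functions $f$ infinitely often. The union of the resulting sets $T$ gives an orthonormal family $\{e_{t/M}\}$ which is complete
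in $\HH$, and hence in $L^2(\mu)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:suff}]
Let $N^{-k}\Lambda$ be a spectrum of $\D_k$ containing $0$. It is rational by Lemma \ref{l:rat}. Each nonzero
$\lambda\in\Lambda$ is a zero of $m_k$, so $\Lambda\subset M^{-1}\Z$. Then $M\Lambda$ is a block spectrum of order $k$, and Lemma
\ref{l:block}(a) and Theorem \ref{t:main} apply.
\end{proof}

For the remaining theorems we need spectra with operator coefficients. Let $G$ be a finite cyclic group, let $A$ be a list of
$n$ elements of $G$, and put $\FT A(\chi)=\sum_{a\in A}\chi(a)$ for $\chi\in\FT G$. An {\em operator spectrum} of $A$ is a family
$(P_\chi)_{\chi\in\FT G}$ of orthogonal projections on a finite-dimensional Hilbert space $\K\neq0$ such that
$$
  \FT A(\psi/\chi)P_\chi P_\psi=0\quad(\chi\ne\psi),\qquad\sum_\chi\rank P_\chi=n\dim\K .
$$
An ordinary spectrum is the case $\K=\C$. The projections $F_\chi=[n^{-1}\chi(a-b)P_\chi]_{a,b\in A}$ on $\C^A\otimes\K$ are
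mutually orthogonal, so their sum is $I$ by the rank condition. Thus the function $W(x)=\sum_\chi\chi(x)P_\chi$ satisfies
\begin{equation}\label{e:W}
  W(0)=nI,\qquad W(a-b)=0\ \text{ for different entries $a,b$ of $A$}.
\end{equation}
In particular $A$ has no repetitions. We call the operator spectrum {\em $\ell$-integral} if, in some basis of $\K$, all entries
of the $P_\chi$ are algebraic numbers that are integral at the primes above $\ell$.

If $A$ lies in a subgroup $H$, then $P_\chi P_\psi=0$ for distinct characters that agree on $H$. Summing the $P_\chi$ over the
characters with a given restriction therefore gives an operator spectrum in $H$. We refer to this as {\em restriction}. It
preserves integrality.

The next lemma is an operator analogue of Tijdeman's dilation theorem \cite{Tij}. The array $g_{ij}$ in its proof was suggested
by the stripes of \cite{Pra}. For square-free orders compare \cite{TZ}.

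\begin{lem}\label{l:remove}
Let $G=\Z/\ell^s\Z\times G'$, where $\ell$ is an odd prime not dividing $n|G'|$. If $A$ has an $\ell$-integral operator spectrum,
then its projection to $G'$ has an operator spectrum consisting of sums of the $P_\chi$.
\end{lem}

\begin{proof}
Let $s\ge1$, and write $\chi(1,0)=e(y_\chi/\ell^s)$ with $y_\chi\in\Z/\ell^s\Z$. For $0\le i<\ell$, let $A_i$ consist of the elements
of $A$ whose first coordinate is $i$ modulo $\ell$. Let $Q_i$ be multiplication by $1_{A_i}$ on $\C^A\otimes\K$. Then
$$
  F_\chi Q_iF_\psi=\FT{A_i}(\psi/\chi)J_{\chi\psi},\qquad
  J_{\chi\psi}=\bigl[n^{-2}\chi(a)\overline{\psi(b)}P_\chi P_\psi\bigr]_{a,b\in A}.
$$

Consider a pair with $P_\chi P_\psi\ne0$ and $y_\chi\ne y_\psi$. Put $\zeta=e((y_\psi-y_\chi)/\ell^s)$ and
$c_i=\zeta^{-i}\FT{A_i}(\psi/\chi)$, so that $\sum_ic_i\zeta^i=0$. The $c_i$ lie in the field generated by $\zeta^\ell$ and the
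$|G'|$-th roots of unity. Over this field $\zeta$ has degree $\ell$ if $\zeta^\ell\ne1$, and has minimal polynomial $\Phi_\ell$
otherwise. Hence the $c_i$ have a common value $c$, and $c=0$ unless $\zeta^\ell=1$.

Let $T_j=\sum\zeta^jcJ_{\chi\psi}$, summed over these pairs, and let $S_i=\sum_{y_\chi=y_\psi}F_\chi Q_iF_\psi$. Then $T_j$ depends only
on $j$ modulo $\ell$, and we have $\sum_{j\bmod \ell}T_j=0$ and $\sum_iS_i=I$. The unitary operator
$Z=\sum_\chi e(y_\chi/\ell^s)F_\chi$ satisfies $Z^jQ_iZ^{-j}=S_i+T_{i-j}$. So all the operators
$$
  g_{ij}=S_i+T_j\qquad(0\le i,j<\ell)
$$
are orthogonal projections. Along any permutation they sum to $I$. Therefore $g_{ij}g_{i'j'}=0$ whenever $i\ne i'$ and $j\ne j'$.

It follows that for $i\ne i'$,
$$
  g_{i0}g_{i'0}=g_{i0}(g_{i'0}-g_{i'1})=g_{i0}(g_{i0}-g_{i1}),
$$
which does not depend on $i'$. Put $R=g_{00}g_{10}$. Since $\ell\ge3$, we have $R=g_{00}g_{20}$ and $g_{10}g_{00}=g_{10}g_{20}$. Hence
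$Rg_{00}=Rg_{20}=R$, and so $R^2=Rg_{10}=R$. On the other hand,
$$
  R=g_{00}\sum_jg_{1j}=\ell\,Q_0S_1 .
$$
As $\ell\nmid n$, the matrix $Q_0S_1$ is $\ell$-integral. An idempotent divisible by $\ell$ is divisible by all powers of $\ell$, so $R=0$.
Thus $g_{00}=g_{00}g_{01}$. These two projections are unitarily conjugate, so they are equal. This means $T_0=T_1$, that is, $c=0$ for
every pair.

Now subtract $(i,0)$ from the elements of $A_i$, obtaining a list $A^*$ in $\ell G$. If $y_\chi=y_\psi$, then
$\FT{A^*}(\psi/\chi)=\FT A(\psi/\chi)$. If $y_\chi\ne y_\psi$ and $P_\chi P_\psi\ne0$, then $\FT{A^*}(\psi/\chi)=\sum_ic_i=0$. So $(P_\chi)$ is
an operator spectrum of $A^*$. Restrict it to $\ell G$ and repeat. The coordinates in $G'$ never change.
\end{proof}

\begin{lem}\label{l:tile}
Let $A\subset\Z$ have $n$ elements. Suppose that its image in a finite quotient $G$ of $\Z$ has an operator spectrum which is
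$\ell$-integral for every odd prime $\ell$ dividing $|G|$ but not $n$. If $\gcd(2n,|G|)$ has at most two prime factors, then $A$ tiles $\Z$.
\end{lem}

\begin{proof}
By Lemma \ref{l:remove} we may assume that every prime factor of $|G|$ divides $2n$. By \eqref{e:W}, $A$ still injects into $G$. Put
$$
  h(x)=\frac{\tr W(x)W(x)^*}{n^2\dim\K}=\frac1{n^2\dim\K}\sum_{\chi,\psi}(\chi/\psi)(x)\tr(P_\chi P_\psi).
$$
Then $h\ge0$, $h(0)=1$ and $\FT h\ge0$, and the definition of an operator spectrum gives $1_A*h\equiv1$. Fan and Kiss \cite[Corollary 7.1]{FK}
prove that a set admitting such an $h$, in a cyclic group whose order has at most two prime factors, tiles that group. Hence $A$ tiles $\Z$.

When $n=p^r$ is a prime power we can argue without \cite{FK}. We claim that if $\chi\ne\psi$ and $P_\chi P_\psi\ne0$, then $\FT A$ vanishes at
the $p$-component of $\psi/\chi$. This is clear if $|G|$ is a prime power, since $\FT A$ has no zero of $2$-power order when $n$ is odd. Otherwise
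$n$ is odd and $|G|=2^ap^b$, and we use induction on $|G|$. If $A$ lies in a coset of $2G$ or of $pG$, translate and restrict.

If it does not, then some difference of elements of $A$ generates $G$. By Galois conjugation, $uA$ has the same operator spectrum for every $u$ prime
to $|G|$. So \eqref{e:W} shows that $W$ vanishes at all generators. Let $\tau_2,\tau_p$ be characters of orders $2$ and $p$. By Fourier inversion,
$P_\chi-P_{\chi\tau_2}$ is unchanged when $\chi$ is multiplied by $\tau_p$. Since $\FT A(\tau_2)\ne0$, the projection $P_\chi$ is the positive part of
this difference, so $P_{\chi\tau_p}=P_\chi$. Thus $\FT A(\tau_p)=0$, and $(P_\chi)$ descends to a common operator spectrum, in $pG$, of the sets
$(A-i)\cap pG$, $0\le i<p$. Induction proves the claim.

Let $p^b$ be the $p$-part of $|G|$, and let $S$ be the set of $1\le s\le b$ with $\Phi_{p^s}\mid A(z)$, after translating $A$ into the nonnegative
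integers. Write the $p$-component of $\chi$ as a fraction $\sum_{s=1}^b a_sp^{-s}$ with $0\le a_s<p$, and colour $\chi$ by $(a_s)_{s\in S}$. By the claim,
the projections of one colour are mutually orthogonal. Hence $n\le p^{|S|}$. Also $p^{|S|}\mid n$, because $\Phi_{p^s}(1)=p$. So (T1) holds, (T2) is
vacuous, and $A$ tiles $\Z$.
\end{proof}

\begin{lem}\label{l:bulk}
If $\mu$ is spectral, then there is a $C$ such that, for each $k$, the image of $\D_k$ in $\Z/N^{C+k}\Z$ has an operator spectrum which is $\ell$-integral
for every odd prime $\ell$ dividing $N$ but not $q$.
\end{lem}

\begin{proof}
Let $G_k=N^{-k}\Z/\Z$. For $\xi\in G_k$ define $\chi_\xi\in L^2(\D^k)$ by $\chi_\xi(w)=e(\xi x(w))$. Choose $C\ge1$ such that all zeros of $m$ in $\Z[1/N]$ lie
in $N^{-C}\Z$. For nonempty $X\subset G_C$ let $V(X)\subset L^2(\D^C)$ be the span of the $\chi_\xi$, $\xi\in X$.

An {\em extension of $X$ of length $k$} is a set $E\subset G_{C+k}$ with $N^kE\subset X$, such that $\chi_\xi\perp\chi_\eta$ whenever $\xi,\eta\in E$ lie in
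different cosets of $G_C$. Its {\em blocks} are its nonempty intersections with these cosets. A block $\xi_0+X'$, where $X'\subset G_C$, spans $\chi_{\xi_0}$
times a copy of $V(X')$ in the last $C$ digits; we call $X'$ its {\em shape}. The span of all the $\chi_\xi$, $\xi\in E$, lies in $V(X)\otimes L^2(\D^k)$. Let
$\alpha_k(X)\le1$ be the largest possible ratio of the dimensions of these two spaces. Call $E$ {\em full} if the spaces are equal, and call $X$ {\em full} if
$\alpha_k(X)=1$ for all $k$.

\medskip\noindent{\it Claim 1: A full $X$ exists. It has full extensions of every length in which all blocks have full shapes.}

Let $E$ be an extension of length $k+j$, and recall that $\ip{\chi_\xi}{\chi_\eta}=\prod_{i\ge0}m(N^i(\eta-\xi))$. If $N^j(\eta-\xi)\notin G_C$, a vanishing
factor must have $i>j$. So $N^jE$ is an extension of length $k$. The part of $E$ lying over a block of $N^jE$ of shape $X'$ is a translate of an extension of
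$X'$ of length $j$. Counting dimensions, we get
\begin{equation}\label{e:sub}
  \alpha_{k+j}(X)\le\alpha_k(X)\max_{X'}\alpha_j(X').
\end{equation}
In particular $\alpha_k(X)$ is nonincreasing in $k$. If no set were full, then $\alpha_k(G_C)$ would tend to $0$ by \eqref{e:sub}.

However, a block spectrum of order $C+k$ meets at least $q^{C+k}/M$ classes modulo $N^{C+k}$. Pick one element $t$ in each. At least $q^{C+k}/M^2$ of these are
congruent modulo $M$ to one of them, say $t_0$. The corresponding points $(t-t_0)/(MN^{C+k})\in G_{C+k}$ give mutually orthogonal vectors. Hence
$\alpha_k(G_C)\ge M^{-2}$, and a full $X$ exists.

Now take $j$ so large that $\alpha_j(X')<1$ for every $X'$ that is not full, and let $E$ be a full extension of $X$ of length $k+j$. Equality in the dimension count
shows that $N^jE$ is full and that its blocks have full shapes. This proves Claim 1.

\medskip
Let $\mathcal P$ be the set of odd primes dividing $N$ but not $q$. For a cyclotomic field $K$, let $\OO\subset K$ be the ring of elements that are integral at all
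primes above $\mathcal P$. It is a principal ideal domain, it is stable under complex conjugation, and $q$ is a unit in it. Suppose $U\subset L^2(\D^j)$ is spanned by
$K$-valued functions. Let $L(U)$ be the module of $\OO$-valued functions in $U$, let $g$ be the Gram determinant of a basis of $L(U)$, and put
$$
  \disc U=[K:\Q]^{-1}\log|\OO/g\OO| .
$$
This is unchanged when $K$ is enlarged, because $L(U)$ is a direct summand of $\OO^{\D^j}$. We have $\disc(U\otimes L^2(\D))=q\disc U$, and the span of a block of shape
$X'$ has the same value of $\disc$ as $V(X')$. For an orthogonal sum $U=\bigoplus U_i$ of such spaces, the change of basis formula for Gram determinants gives
\begin{equation}\label{e:disc}
  \sum_i\disc U_i\ge\disc U,\quad\text{with equality if and only if}\quad L(U)=\bigoplus_iL(U_i).
\end{equation}

Among the full sets choose $X$ for which $\disc V(X)/\dim V(X)$ is largest. Let $E$ be an extension of length $k+C$ as in Claim 1, and let $U=V(X)\otimes L^2(\D^{k+C})$.

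\medskip\noindent{\it Claim 2: The projections of $U$ onto the spans of the blocks of $E$ preserve $L(U)$.}

These spans $U_i$ are orthogonal and their sum is $U$. By the choice of $X$,
$$
  \sum_i\disc U_i\le\frac{\disc V(X)}{\dim V(X)}\sum_i\dim U_i=\disc U .
$$
So equality holds in \eqref{e:disc}, which proves Claim 2.

\medskip
Finally, write a word of length $2C+k$ as $uwv$, with $u,v\in\D^C$ and $w\in\D^k$. Then $U=L^2(\D^k)\otimes\K$, where $\K=V(X)\otimes L^2(\D^C)$ carries the variables $u$ and
$v$. The blocks of $E$ are indexed by the values $\eta=N^C\xi\in G_{C+k}$, and
$$
  \chi_\xi(uwv)=e(\eta x(w))\cdot e(N^k\eta x(u))\,e(\xi x(v)).
$$
So the block with index $\eta$ spans $e(\eta x(w))\otimes P_\eta\K$ for some orthogonal projection $P_\eta$. Put $P_\eta=0$ for the other $\eta\in G_{C+k}$. The blocks are
orthogonal and span $U$, so $(P_\eta)$ is an operator spectrum of $\D_k$. The projection onto a block has the matrix $[q^{-k}e(\eta(a-b))P_\eta]_{a,b\in\D_k}$. By Claim 2,
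each $P_\eta$ preserves $L(\K)$, which is the required integrality.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:tile}]
If $\mu$ is spectral, then $|\D_k|=q^k$ by Lemma \ref{l:nec}, and $\D_k$ tiles $\Z$ by Lemmas \ref{l:bulk} and \ref{l:tile}.

Conversely, suppose that every $\D_k$ is a tile with $q^k$ elements. If a prime $p$ divided $q$ but not $N$, then $\D(z)$ and $\D_2(z)=\D(z)\D(z^N)$ would be divisible by the
same $\Phi_{p^s}$. This contradicts (T1) for $\D$ and $\D_2$. Hence $q$ has at most two prime factors. So each $\D_k$ satisfies (T1) and (T2) and is spectral, and Theorem
\ref{t:suff} applies.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{c:pp}]
Let $S=\{s\geq 1:\Phi_{p^s}\mid\D(z)\}$ and $v=v_p(N)$. Then $\Phi_{p^s}$ divides $\prod_{j<k}\D(z^{N^j})$ exactly when $s$ lies in $S_k=S+v\{0,\dots,k-1\}$. If $\mu$ is
spectral, Theorem \ref{t:tile} and (T1) give $|S_k|=rk$ for all $k$. This is equivalent to the stated condition.

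Conversely, let $|S_k|=rk$. The $q^k$ numbers $\xi=\sum_{s\in S_k}a_sp^{-s}$, $0\le a_s<p$, give mutually orthogonal functions $e(\xi x(w))$ on $\D^k$. So $\D_k$ has $q^k$
elements and is spectral, and Theorem \ref{t:suff} applies. If $q=p$, then $\Phi_{p^s}\mid\D(z)$ means that $\D\equiv p^{s-1}\{0,\dots,p-1\}\pmod{p^s}$, and $\gcd(\D)=1$
forces $s=1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:fug}]
By Lemma \ref{l:rat}, $A$ has a rational spectrum. This is an operator spectrum with $\K=\C$ in some finite quotient of $\Z$. It is integral at every prime, so Lemma
\ref{l:tile} applies.
\end{proof}

\section{Examples and Open Questions}

The proof of Theorem \ref{t:main} gives an algorithm. Take for $M$ the least common multiple of the $s$ with $\Phi_s\mid\D(z)$, or $M=1$ if there are none. Compute the families
$\X_i$ until they stabilize. Then search the subsets of $\Z/MN^M\Z$ for a block spectrum of order $M$ whose nonempty patterns lie in the stable family. The measure is spectral
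exactly when the search succeeds. Every step is exact linear algebra over a cyclotomic field. We make no claim about efficiency.

\begin{exam}
Let $p$ be prime and $\D=\{0,\dots,p-1\}+p^3\{0,\dots,p-1\}$, so that $\D(z)=\Phi_p(z)\Phi_{p^4}(z)$. By Corollary \ref{c:pp}, $\mu_{N,\D}$ is spectral if and only if
$v_p(N)\notin\{0,1,3\}$. For $N=p^2$ there is no compatible pair, since the digits are not distinct modulo $N$. The case $p=2$ agrees with \cite{AHL}.
\end{exam}

\begin{exam}
The higher sets $\D_k$ cannot be dropped from Theorem \ref{t:tile}. Let $\D=\{0,1,2,6,7,8\}$, so that $\D(z)=\Phi_3\Phi_4\Phi_{12}$. Since
$\D\oplus\{0,3\}=\{0,\dots,11\}$, the set $\D$ tiles $\Z$ and $\mu_{12,\D}$ is spectral. For $N=30$ the digits are distinct modulo $N$, and $q$ divides $N$. But $\D_2(z)$ is
divisible by $\Phi_4$ and $\Phi_9$ and not by $\Phi_{36}$. So $\D_2$ does not tile, and $\mu_{30,\D}$ is not spectral.
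\end{exam}

The first case not covered by Theorem \ref{t:tile} is $q=15$ with $30\mid N$. The reason is that Lemma \ref{l:remove} needs $\ell\ge3$. Does that lemma hold for $\ell=2$? If so,
Theorem \ref{t:tile} would hold whenever $q$ has at most two prime factors. With three primes the function $h$ of Lemma \ref{l:tile} is no longer enough, since Fan and Kiss
construct a non-tile that admits one \cite{FK,CLZ}.

Theorem \ref{t:main} decides spectrality in all these cases, but does not say whether the answer is always a tiling condition. We expect that it is. The following would be the
sharp form of part (c) of the conjecture in \cite{LW}.

\begin{conj}
For all $N$ and $\D$, the measure $\mu_{N,\D}$ is spectral if and only if every $\D_k$ has $q^k$ elements and tiles $\Z$.
\end{conj}

The ``if'' part follows from Theorem \ref{t:suff}, \cite{Lab} and \cite{Pra}. By Theorem \ref{t:LW}, the ``only if'' part would imply that every spectral subset of a finite cyclic
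group tiles $\Z$. This is the open half of Fuglede's conjecture in dimension one.

\begin{thebibliography}{99}

\bibitem{AHL} L.-X. An, X.-G. He and C.-K. Lai, {\em Classification of spectral self-similar measures with four-digit elements}, Asian J. Math. 27 (2023), 467--492.

\bibitem{AL} L.-X. An and C.-K. Lai, {\em Product-form Hadamard triples and its spectral self-similar measures}, Adv. Math. 431 (2023), 109257.

\bibitem{Cao} Y.-S. Cao, {\em Spectrality of self-similar measures with three element digit sets}, Pure Math. 12 (2022), 218--232.

\bibitem{CLZ} M.-L. Chen, J.-C. Liu and J. Zheng, {\em Weak tiling and spectrality of self-similar measures}, arXiv:2612.34334.

\bibitem{CM} E. Coven and A. Meyerowitz, {\em Tiling the integers with translates of one finite set}, J. Algebra 212 (1999), 161--174.

\bibitem{Dai} X.-R. Dai, {\em When does a Bernoulli convolution admit a spectrum?}, Adv. Math. 231 (2012), 1681--1693.

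\bibitem{DC} Q.-R. Deng and J.-B. Chen, {\em Uniformity of spectral self-affine measures}, Adv. Math. 380 (2021), 107568.

\bibitem{DHL} D. Dutkay, J. Haussermann and C.-K. Lai, {\em Hadamard triples generate self-affine spectral measures}, Trans. Amer. Math. Soc. 371 (2019), 1439--1481.

\bibitem{FK} Fan and Kiss, {\em Positive-definite weak tilings in cyclic groups}, arXiv:2612.15147.

\bibitem{FS} X.-Y. Fu and Z.-J. Song, {\em Rational spectra for finite Hadamard pairs and bounded spectral sets on the real line}, arXiv:2607.19858.

\bibitem{JP} P. Jorgensen and S. Pedersen, {\em Dense analytic subspaces in fractal $L^2$-spaces}, J. Anal. Math. 75 (1998), 185--228.

\bibitem{Lab} I. {\L}aba, {\em The spectral set conjecture and multiplicative properties of roots of polynomials}, J. London Math. Soc. 65 (2002), 661--671.

\bibitem{LW} I. {\L}aba and Y. Wang, {\em On spectral Cantor measures}, J. Funct. Anal. 193 (2002), 409--420.

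\bibitem{Li} J. Li, {\em Homogeneous spectral self-similar measures on the line satisfy the open set condition}, arXiv:2612.20347.

\bibitem{Lu} Z.-Y. Lu, {\em Integer reciprocal contraction ratios of self-similar spectral measures}, arXiv:2611.38773.

\bibitem{Pra} J. Prajapati, {\em Coven--Meyerowitz T2 necessity through coprime stripe collapse}, arXiv:2609.22280.

\bibitem{SW} Z.-J. Song and W.-J. Wang, {\em Fuglede's conjecture holds on $\Z_{p^aq^b}$}, arXiv:2611.38476.

\bibitem{Str} R. Strichartz, {\em Mock Fourier series and transforms associated with certain Cantor measures}, J. Anal. Math. 81 (2000), 209--238.

\bibitem{TZ} H. Tan and Y. Zhang, {\em Fuglede's conjecture for cyclic groups of square-free order}, arXiv:2610.02218.

\bibitem{Tij} R. Tijdeman, {\em Decomposition of the integers as a direct sum of two subsets}, in Number Theory (Paris, 1992--1993), Cambridge Univ. Press, 1995, 261--276.

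\bibitem{Four} {\em Existence of Fourier bases for a class of self-affine measures with four digits}, arXiv:2612.49629.

\bibitem{Five} {\em Spectrality of self-similar measures with five-element integer digit set}, arXiv:2612.42260.

\end{thebibliography}

\end{document}
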